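\documentclass[pre,onecolumn,10pt]{revtex4-1}
\usepackage{amsmath,amssymb}
\DeclareMathOperator{\sech}{sech}

\begin{document}

\title{Instability of dark solitons and vortices in defocusing media with
power-law and uniform nonlinearity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A defocusing cubic nonlinearity whose strength grows as $r^{\alpha}$, with
$\alpha\leq D$ in dimension $D$, supports localized dark solitons (LDSs) in one
dimension (1D) and localized dark vortices (LDVs) in two dimensions (2D).
Earlier simulations assigned stability regions to the single-notch LDS and to
the LDVs with vorticities $S=1$ and $2$. We prove that there are no such regions
in the infinite medium. The single-notch LDS, and the LDVs with all $S\geq1$, are
exponentially unstable for every $0<\alpha\leq D$ and every propagation
constant. The proof also covers $\alpha=0$ with $S\geq2$. It thus establishes the
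dynamical instability of every multiply charged vortex of the uniform
Gross-Pitaevskii equation. Each of these states admits a perturbation with
negative energy, and comparison arguments show that it cannot be decoupled from
the sound waves. The instability is proved for both the linearized and the full
equation. No small parameter or numerical input is used.
\end{abstract}

\maketitle

\section{Introduction}

A self-repulsive medium can confine waves if the repulsion grows toward its
periphery. When the growth is faster than $r^{D}$, the confined states are
bright solitons with a finite norm \cite{Bor1,Bor2}. Zeng and Malomed \cite{ZM}
considered the slower growth, $r^{\alpha}$ with $\alpha\leq D$, and found weakly
localized counterparts of dark solitons and vortices. From simulations in finite
domains they concluded that, for moderate propagation constants, the fundamental
LDS is stable at $\alpha\lesssim0.55$, and the LDVs with $S=1$ and $2$ are stable
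at $\alpha\lesssim0.90$ and $0.88$, respectively. Stable dark states were later
reported, also numerically, for other nonlinearity landscapes \cite{Flat}.

There is a reason to expect the opposite in an infinite medium. A dark soliton
moving on a nonuniform background emits sound \cite{Parker}, and a mode with
negative energy grows when it radiates. For black solitons in weak decaying
potentials, this instability was established perturbatively by Pelinovsky and
Kevrekidis \cite{PK}. Beyond perturbation theory, the difficulty is that the
radiation amplitude may vanish. The negative energy is then carried by a
nongrowing localized mode, whose frequency is embedded in the continuous
spectrum \cite{CPV}.

The same difficulty arises for multiple vortices in the uniform medium. They are
saddle points of the energy \cite{OS}, and their Morse indices have recently
been determined for $S=2,3$ \cite{dP} and, with computer assistance, for
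$4\leq S\leq8$ \cite{Rens}. This does not decide the conservative dynamics, and
both stability and instability have been claimed for the double vortex (see the
account in Ref.~\cite{GC}). Its complex eigenvalue was obtained by Jonsson,
Ovchinnikov, Sigal, and Ting \cite{JOST}. The instability has also been studied
by numerical and semiclassical methods \cite{Take,GC,Patrick}. We are not aware
of an earlier proof for arbitrary $S$, or of any proof for the model of
Ref.~\cite{ZM}.

The objective of this work is to settle both problems by excluding the embedded
modes. We start from the idea of following their signs inward from infinity,
which Collot, Germain, and Pacherie introduced for ground states of focusing
equations \cite{CGP} (see also Ref.~\cite{Kim}). For the present excited states
this is not sufficient. It is completed by a matching argument in 1D and by a
reflection argument in 2D.

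Section II states the result and reduces it to three properties of the
linearized equations. They are proved for the LDS in Sec.~III and for the
vortices in Sec.~IV. Section V discusses the consequences and limits of the
result.

\section{The model and the instability criterion}

\subsection{The underlying equations and the main result}

The model of Ref.~\cite{ZM} is
$i\psi_{z}=-\frac12\nabla^{2}\psi+g_{0}r^{\alpha}|\psi|^{2}\psi$, with $g_0>0$.
For a propagation constant $k<0$, the substitution
\[
\psi=\left[|k|(2|k|)^{\alpha/2}/g_{0}\right]^{1/2}e^{ikz}\,
\Psi\big(\sqrt{2|k|}\,\mathbf r,\,|k|z\big)
\]
casts it in the form
\begin{equation}
i\Psi_{t}=-\nabla^{2}\Psi-\Psi+r^{\alpha}|\Psi|^{2}\Psi. \label{NLS}
\end{equation}
In particular, stability in the infinite medium cannot depend on $k$.

The vortex is the stationary solution $\phi=f(r)e^{iS\theta}$, with integer
$S\geq1$. The fundamental LDS is $\phi=f(|x|)\,\mathrm{sgn}\,x$, and for it we put
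$S=0$. In both cases $f(0)=0$, $f>0$ at $r>0$, and
\begin{equation}
\Delta f=\left(S^{2}/r^{2}+W-1\right)f,\qquad W\equiv r^{\alpha}f^{2},\qquad
W(\infty)=1, \label{stat}
\end{equation}
where $\Delta=\partial_{r}^{2}+(D-1)r^{-1}\partial_{r}$. We write
$\beta=\alpha/2$.

Consider perturbed solutions
$\Psi=\phi+a(r)e^{2iS\theta-i\omega t}+\bar b(r)e^{i\bar\omega t}$, with $a,b$
even in 1D. The linearization yields
\begin{equation}
H_{2S}a+Wb=\omega a,\qquad H_{0}b+Wa=-\omega b,\qquad
H_{n}\equiv-\Delta+n^{2}/r^{2}+2W-1. \label{BdG}
\end{equation}
In terms of $u=b+a$ and $w=b-a$, these equations are
\begin{equation}
L_{+}u=-\Omega w,\quad L_{-}w=-\Omega u,\qquad
L_{\pm}\equiv-\Delta+\frac{2S^{2}}{r^{2}}+(2\pm1)W-1,\quad
\Omega\equiv\omega-\frac{2S^{2}}{r^{2}}. \label{uw}
\end{equation}

\medskip\noindent\textbf{Main result.} \emph{Suppose that one of the following
holds:}
\begin{equation}
\begin{array}{lll}
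D=1, & & 0<\alpha\leq1;\\
D=2, & S=1, & 0<\alpha\leq2;\\
D=2, & S\geq2,\quad & 0\leq\alpha\leq S(2S-1)/(S+1).
\end{array}\label{range}
\end{equation}
\emph{Then the state $\phi$ exists and is unique, and Eq.~(\ref{BdG}) has an
exponentially localized solution with $\mathrm{Im}\,\omega>0$. Moreover,
Eq.~(\ref{NLS}) has an exact solution $\Psi\neq\phi$, defined at $t\leq0$, such
that $e^{\epsilon\sqrt{1+r^2}}(\Psi-\phi)\to0$ exponentially in the Sobolev space
$H^{2}$ as $t\to-\infty$, for some $\epsilon>0$.}

\medskip
The last statement means that arbitrarily small localized disturbances grow to
a fixed size. Since $S(2S-1)/(S+1)\geq2$ at $S\geq2$, the range (\ref{range})
includes all $0<\alpha\leq D$ for every vorticity.

\subsection{The stationary states and their tails}

Write $f=r^{j}h$, with $j=1$ in 1D and $j=S$ in 2D. Then Eq.~(\ref{stat})
becomes a radial equation in dimension $d=D+2j$:
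\begin{equation}
h''+(d-1)h'/r+(1-W)h=0,\qquad h'(0)=0. \label{h}
\end{equation}
Let $\gamma=j+\beta$ and $\tau=r^{2}/(r^{2}+c)$. For
$h=M(r^{2}+c)^{-\gamma/2}$, the left-hand side of Eq.~(\ref{h}), divided by $-h$,
equals
\[
(\gamma/c)(1-\tau)\left[d-(\gamma+2)\tau\right]-1+M^{2}\tau^{\gamma}.
\]
This is nonpositive for $M=1$, $c=\gamma d$, and positive for $c=\gamma d/2$ and
large $M$. These ordered sub- and supersolutions enclose a positive radial
solution.

The function $F=\sqrt W$ obeys
\begin{equation}
F''+\frac{D-1-2\beta}{r}F'=F\left(F^{2}-1+\frac{\delta}{r^{2}}\right),\qquad
\delta\equiv S^{2}-\beta(\beta+2-D). \label{F}
\end{equation}
Any limit of its translates to infinity is a bounded solution of $F''=F^{3}-F$
on the line with $F\geq1$. Such a solution is convex, hence equal to $1$. Thus
$W(\infty)=1$. The equation for $1-F$ is linear, with potential $F(1+F)\to2$ and
source $\delta F/r^{2}$. Comparison with
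$(\delta/2\pm\epsilon)r^{-2}\pm Ce^{-r}$, for arbitrary $\epsilon>0$, gives
\begin{equation}
r^{2}(1-W)\to\delta\quad\text{at }r\to\infty. \label{tail}
\end{equation}
For two solutions,
$\nabla\cdot[h_{2}^{2}\nabla(h_{1}/h_{2})]=h_{1}h_{2}(W_{1}-W_{2})$ in dimension
$d$. Hence $h_{1}/h_{2}$, which tends to $1$, cannot have a maximum above $1$.
This proves uniqueness.

\subsection{The instability criterion}

Integrals without limits are taken over $r>0$ with the measure $r^{D-1}dr$, and
$\|\cdot\|$ is the corresponding $L^2$ norm. For $\xi=(a,b)$, the energy and the
Bogoliubov norm are the Hermitian forms
\begin{gather}
Q(\xi)=\frac12\int\left(|u'|^{2}+|w'|^{2}+\mathcal V\right),\qquad
J(\xi)=\|a\|^{2}-\|b\|^{2}=-\mathrm{Re}\int u\bar w, \label{QJ}\\
\mathcal V=\left(3W-1+\frac{2S^{2}}{r^{2}}\right)|u|^{2}
+\left(W-1+\frac{2S^{2}}{r^{2}}\right)|w|^{2}
-\frac{4S^{2}}{r^{2}}\mathrm{Re}(u\bar w).\notag
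\end{gather}
Equation (\ref{BdG}) means that $Q(\xi,\cdot)=\omega J(\xi,\cdot)$. By
Eq.~(\ref{tail}), for any $0<\delta_{1}<S^{2}+\beta(\beta+2-D)$ there is $R$ such
that
\begin{equation}
\mathcal V\geq|u|^{2}+\delta_{1}|w|^{2}/r^{2}\quad\text{at }r>R. \label{V}
\end{equation}
Define the energy space $X$ by the norm
\[
\|\xi\|_{X}^{2}=\int\left[|a'|^{2}+|b'|^{2}+S^{2}|a|^{2}/r^{2}+|u|^{2}
+|w|^{2}/(1+r^{2})\right].
\]
Compactly supported vectors are dense in $X$. By Eq.~(\ref{V}), $Q+K$ is
equivalent to $\|\cdot\|_{X}^{2}$, where $K(\xi)=C\int_{r<R}(|a|^{2}+|b|^{2})$
with large $C$. Solutions of Eq.~(\ref{BdG}) in $X$ are $C^{1}$ up to the center,
with $b'(0)=0$, and with $a'(0)=0$ in 1D or $a(0)=0$ in 2D. Let $Z$ be the
finite-dimensional space of such solutions with $\omega=0$.

\emph{A solution $\xi\in X$ with $\mathrm{Im}\,\omega>0$ exists under the
following conditions.}
\begin{enumerate}
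\item[(i)] $Q$ takes a negative value on $X$.
\item[(ii)] Every nonzero element of $Z$ has $(1+r)u\in L^{2}$, $w\in L^{2}$, and
$J<0$.
\item[(iii)] There is no nonzero solution in $X$ with real $\omega\neq0$.
\end{enumerate}
This is a version of Pontryagin's argument for indefinite metrics
\cite{Pont,CPV}. We prove it directly, because here the continuous spectrum has
no gap.

Choose a sequence of compactly supported vectors which, for every ball of
integer radius, is dense among the elements of $X$ supported in that ball. Let
$X_{n}$ be spanned by its first $n$ members, by $Z$, and by the images of all
these vectors under $(a,b)\mapsto(a,-b)$. Then $J$ is nondegenerate on $X_{n}$.
By (ii), $X_{n}=Y_{n}\oplus Z$, where $Y_{n}$ is the $J$-orthogonal complement of
$Z$, and $J$ is nondegenerate on $Y_{n}$. By (i), $Q$ takes a negative value on
$Y_{n}$ for large $n$.

Define the matrix $A_{n}$ on $Y_{n}$ by $Q(\xi,\xi')=J(A_{n}\xi,\xi')$. It has an
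eigenvector $\xi_{n}$ with $Q(\xi_{n})\leq0$. Indeed, an eigenvector with a
nonreal eigenvalue, or one that starts a nontrivial Jordan chain, has $J=Q=0$. If
there are no such eigenvectors, $Y_{n}$ is a $Q$-orthogonal sum of eigenspaces,
and $Q$ takes a negative value on one of them. The relation
\[
Q(\xi_{n},\xi')=\omega_{n}J(\xi_{n},\xi')
\]
holds for all $\xi'\in X_{n}$, as both sides vanish for $\xi'\in Z$.

Normalize $K(\xi_{n})=1$. Then $\xi_{n}$ is bounded in $X$. A subsequence
converges weakly, and strongly in $L^{2}$ on bounded sets, to some $\xi$ with
$K(\xi)=1$. Taking a member $\xi'$ of the chosen sequence with
$J(\xi,\xi')\neq0$, we see that $\omega_{n}$ has a finite limit $\omega$. Hence
$\xi$ solves Eq.~(\ref{BdG}). By (ii), the functionals $J(\cdot,\xi_0)$ with
$\xi_0\in Z$ are continuous on $X$, so $\xi$ is $J$-orthogonal to $Z$. Therefore
$\xi\notin Z$ and $\omega\neq0$. By (iii), $\omega$ is not real. Complex
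conjugation, if necessary, makes $\mathrm{Im}\,\omega>0$, which completes the
proof.

\subsection{Tails and signs of the eigenmodes}

At large $r$, the vector $\mathbf y=r^{(D-1)/2}(u,w)$ obeys
\[
\mathbf y''=\left[\begin{pmatrix}2&\omega\\ \omega&0\end{pmatrix}
+O(r^{-2})\right]\mathbf y .
\]
The eigenvalues of the constant matrix are $1\pm\sqrt{1+\omega^{2}}$. For
nonreal $\omega$ neither lies in $(-\infty,0]$, so solutions in $X$ decay
exponentially.

For real $\omega\neq0$ we use Levinson's theorem \cite{CL}: if a constant
first-order system with simple eigenvalues is given an integrable perturbation,
it retains a basis of solutions with the unperturbed asymptotics. The two
oscillating solutions have $u\notin L^{2}$, and a third one grows. A nonzero
solution in $X$ can therefore be normalized to be real, with
\begin{equation}
r^{(D-1)/2}e^{\kappa r}(u,w)\to(\kappa^{2},\omega),\qquad
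\kappa^{2}=1+\sqrt{1+\omega^{2}}. \label{asym}
\end{equation}

For an operator $A=-\Delta+V(r)$, an exponentially decaying $v$, and $\zeta$ of
at most polynomial growth (both together with their derivatives),
\begin{equation}
-r^{D-1}(\zeta v'-v\zeta')=\int_{r}^{\infty}(vA\zeta-\zeta Av)\,\rho^{D-1}d\rho.
\label{Wr}
\end{equation}
If $\zeta>0$ and the integrand is positive, then $v/\zeta$ decreases, so $v$
cannot reach zero as $r$ is reduced. Since $L_{\pm}f\geq0$, we can apply this with
$\zeta=f$ to both equations (\ref{uw}), starting from Eq.~(\ref{asym}). The
result is
\begin{equation}
\begin{array}{ll}
\omega>0:\quad & u>0,\ w>0\ \text{ at all }r>0\text{ where }\Omega\geq0;\\
\omega<0: & u>0,\ w<0\ \text{ at all }r>0.
\end{array}\label{signs}
\end{equation}

\subsection{The nonlinear instability}

The last part of the main result follows from the linear instability by
Lyapunov's method of exponential series. For
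$\mathbf v=(\Psi-\phi,\bar\Psi-\bar\phi)$, Eq.~(\ref{NLS}) reads
$\mathbf v_{t}=\mathcal A\mathbf v+\mathcal N(\mathbf v)$. Here $\mathcal A$ is
$\mathrm{diag}(i,-i)\nabla^{2}$ plus a bounded matrix. The term $\mathcal N$ is
quadratic and cubic, with coefficients $O(1+r^{\alpha})$.

At large $r$, conjugation by $\mathrm{diag}(e^{iS\theta},e^{-iS\theta})$ makes
$\mathcal A$ asymptotic to a constant-coefficient operator with imaginary
spectrum. A cutoff then gives, at $\mathrm{Re}\,\lambda>0$,
\[
\|\mathbf v\|_{H^{2}}\leq C\|(\lambda-\mathcal A)\mathbf v\|_{L^{2}}
+C\|\mathbf v\|_{L^{2}(r<R)},
\]
with $C,R$ depending on $\lambda$. Thus $\lambda-\mathcal A$ is semi-Fredholm. Its
index is constant in this half-plane \cite{Kato}, and it is zero because the
operator is invertible at large $\mathrm{Re}\,\lambda$. The spectrum in the
half-plane thus consists of eigenvalues with bounded real parts. Choose one,
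$\lambda$, such that $2\,\mathrm{Re}\,\lambda$ exceeds the supremum of the real
parts. Then all $\lambda_{mn}=m\lambda+n\bar\lambda$ with $m,n\geq0$ and
$m+n\geq2$ lie outside the spectrum.

Let $\mathcal E_{s}$ be the space of $\mathbf v$ with
$e^{\epsilon\sqrt{1+r^{2}}}\mathbf v\in H^{s}$. The weight changes $\mathcal A$ by
a first-order operator of size $O(\epsilon)$. For small $\epsilon$, this has two
consequences.

First, $\lambda-\mathcal A$ keeps index zero. The weight can only reduce its
kernel and enlarge its cokernel, so the kernel is unchanged. An eigenvector
$\mathbf e$ therefore belongs to $\mathcal E_{2}$.

Second, the operators
$(\lambda_{mn}-\mathcal A)^{-1}:\mathcal E_{0}\to\mathcal E_{2}$ are uniformly
bounded. For large $m+n$, this follows from a Neumann series and the bound
$|\lambda_{mn}\pm ip^{2}|\geq c(|\lambda_{mn}|+p^{2})$ on the free symbol. For the
finitely many other values, it follows from the smallness of $\epsilon$.

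The products in $\mathcal N$ are bounded from $\mathcal E_{2}$ to
$\mathcal E_{0}$, as the additional exponential factor absorbs $r^{\alpha}$. Put
\[
\mathbf v=\sum_{m+n\geq1}\mathbf v_{mn}e^{\lambda_{mn}t},\qquad
\mathbf v_{10}=\varepsilon\mathbf e,\quad
\mathbf v_{01}=\varepsilon\,\mathcal C\mathbf e,
\]
where $\mathcal C(v_{1},v_{2})=(\bar v_{2},\bar v_{1})$, and the phase of
$\mathbf e$ is such that $\mathbf e+\mathcal C\mathbf e\neq0$. For small
$\varepsilon$, the equations
$\mathbf v_{mn}=(\lambda_{mn}-\mathcal A)^{-1}\mathcal N_{mn}(\mathbf v)$, $m+n\geq2$,
define a contraction in the norm $\sum\|\mathbf v_{mn}\|_{\mathcal E_{2}}$. It
preserves the relation $\mathcal C\mathbf v_{mn}=\mathbf v_{nm}$. Its fixed point
is the required solution.

It remains to verify conditions (i)--(iii).

\section{Results for one-dimensional localized dark solitons}

In this section $r=x$, $S=0$, $\Omega=\omega$, and $0<\beta\leq1/2$.

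\subsection{The shape of the soliton}

Let $\sigma=f'/f$ and $T=W^{1/3}$. We have $\sigma'=W-1-\sigma^{2}$,
$T'/T=\frac23(\sigma+\beta/x)$, and
$(\sigma+\beta/x)^{2}\leq(1+\beta)(\sigma^{2}+\beta/x^{2})$. Together these give
\begin{equation}
T''\leq-\tfrac23(1-T^{3})T. \label{T}
\end{equation}
So $T$ is strictly concave wherever $T<1$. Also, $T(0)=0$, and $T>1$ at large $x$
by Eq.~(\ref{tail}). Hence $W$ increases from $0$ to $1$ on an interval
$[0,x_{1}]$, and $W\geq1$ afterwards. Multiplying Eq.~(\ref{T}) by $T'$ and
integrating up to $x_{1}$, we obtain
\begin{equation}
T'^{2}\geq\tfrac23(1-T^{2})-\tfrac4{15}(1-T^{5})\geq\tfrac25(1-T^{2})^{2},
\qquad 0<x<x_{1}. \label{T2}
\end{equation}
The difference of the last two expressions is $\frac2{15}T^{2}(1-T)^{2}(1+2T)$. In
particular, $T\geq\tanh(\sqrt{2/5}\,x)$, a rigorous counterpart of the
deformed-tanh fit used in Ref.~\cite{ZM}.

The profile $f$ is concave on $(0,x_{1})$, and it is convex and decaying beyond
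$x_1$. Its maximum is therefore at some $x_{m}<x_{1}$. The function
$f'^{2}-(1-W)^{2}/(2x^{\alpha})$ has the derivative
$\beta x^{-\alpha-1}(1-W^{2})$, which is positive on $(0,x_{m})$, and the function
is negative at $x_{m}$. Consequently,
\begin{equation}
\sqrt{2W}\,\sigma\leq1-W,\qquad 0<x\leq x_{m}. \label{sig}
\end{equation}

\subsection{Negative energy and zero modes}

The vector $(u,w)=(0,f)$ belongs to $X$ and has $Q=0$. It is not in the kernel of
$Q$, because $f'(0)\neq0$. Hence $Q$ takes negative values, and (i) holds.

At $\omega=0$, the equations (\ref{uw}) decouple. A solution of $L_{-}w=0$ which
is not proportional to $f$ grows as $x^{1+\beta}$, and $f$ violates the condition
$w'(0)=0$. So $w=0$. A nonzero decaying solution of $L_{+}u=0$ has one sign, by
Eq.~(\ref{Wr}) with $\zeta=f$. But $u'(0)=f''(0)=0$ implies
\[
0=\int uL_{+}f'=-\alpha\int x^{\alpha-1}f^{3}u,
\]
which is impossible. Thus $Z=\{0\}$, and (ii) holds.

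\subsection{The absence of embedded modes}

Suppose that there is a mode with real $\omega\neq0$. Changing the sign of $w$ if
necessary, we take $\omega>0$. Then $u,w>0$ by Eq.~(\ref{signs}). Integration of
the sum of Eqs.~(\ref{uw}) gives
$\int[(3W-1+\omega)u+(W-1+\omega)w]=0$, so that $\omega<1$.

We first select a matching point. Let $E(s)$ be the lowest eigenvalue of $L_{-}$
on $(0,s)$, with the Neumann condition at $0$ and the Dirichlet condition at $s$.
It is continuous, and it tends to $+\infty$ as $s\to0$. The trial function $f'$,
for which $L_{-}f'=-W'f$, shows that $E(x_{m})<0$. Hence there is
$x_{*}\in(0,x_{m})$ such that, with $W_{*}=W(x_{*})$,
\begin{equation}
E(x_{*})=\mu\equiv\sqrt{W_{*}^{2}+\omega^{2}}-W_{*}\in(0,1),\qquad
x_{*}\geq\frac{\pi}{2\sqrt{1+\mu}}. \label{match}
\end{equation}
The last bound follows from $W\geq0$. If $\chi>0$ is the corresponding
eigenfunction, then
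\begin{equation}
\int_{0}^{x_{*}}\chi\,(L_{-}-\mu)v\,dx=\chi'(x_{*})v(x_{*})
\quad\text{whenever }v'(0)=0. \label{Green}
\end{equation}

Define $\Lambda=\omega^{2}/\mu=2W_{*}+\mu=W_{*}+\sqrt{W_{*}^{2}+\omega^{2}}$. We
claim that $\Lambda<2$. This is immediate if $W_{*}\leq3/4$. If $W_{*}>3/4$, then
$\mu<1/2$, so $2W_{*}>1+\mu$. Equation (\ref{Green}) with $v=f'$ gives
\[
|\chi'(x_{*})|f'(x_{*})\geq\mu\int_{0}^{x_{*}}\chi f'\,dx
=\mu\int_{0}^{x_{*}}|\chi'|f\,dx\geq\frac{\mu x_{*}}{3}|\chi'(x_{*})|f(x_{*}).
\]
In the last step we used that $f$ and $|\chi'|$ are concave and vanish at $0$. For
$|\chi'|$, this holds because $-\chi''=(1+\mu-W)\chi$ decreases. Equations
(\ref{sig}) and (\ref{match}) now yield $1-W_{*}\geq\pi\mu/6>\mu/2$, which proves
the claim.

The combination $y=u-(\omega/\mu)w$ satisfies, by Eq.~(\ref{uw}),
\begin{equation}
(L_{-}-\mu)y=2(W_{*}-W)u,\qquad
(L_{+}-\Lambda)y=-2(W-W_{*})(\omega/\mu)w. \label{y}
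\end{equation}
The first relation and Eq.~(\ref{Green}) give $y(x_{*})<0$. On the other hand,
$y/u\to1-\Lambda/\kappa^{2}>0$ at infinity. So $y$ has a last zero $x_{0}>x_{*}$,
and beyond it $y>0$ and $(L_{+}-\Lambda)y<0$. This contradicts Eq.~(\ref{Wr}) at
$x_{0}$, provided that $L_{+}-\Lambda$ has a positive bounded supersolution
$\zeta$ on $(x_{*},\infty)$.

To construct $\zeta$, let $T_{*}=T(x_{*})$ and
\[
s=\sqrt{2/5}\,(x-x_{*})+\mathrm{artanh}\,T_{*},\qquad \tau=\tanh s .
\]
By Eq.~(\ref{T2}), $T\geq\tau$ at $x\geq x_{*}$. Therefore
$1-W\leq1-\tau^{3}\leq\frac32\sech^{2}s$, and the potential of $L_{+}-\Lambda$ is
not smaller than that of
\[
\tfrac25\left[-\partial_{s}^{2}-12\sech^{2}s+\tfrac52(2-\Lambda)\right].
\]
The operator $-\partial_{s}^{2}-12\sech^{2}s+m^{2}$ annihilates the Legendre
function $P_{3}^{m}(\tau)$.

If $T_{*}^{2}\geq3/5$, we use $\Lambda<2$ and $m=0$, taking
$\zeta=\tau(5\tau^{2}-3)$. If $T_{*}^{2}<3/5$, then $W_{*}<0.47$ and
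$\Lambda<8/5$. We then use $m=1$, taking $\zeta=(5\tau^{2}-1)\sech s$. This
function is positive, because Eqs.~(\ref{T2}) and (\ref{match}) give
$T_{*}\geq\tanh[\pi/(2\sqrt5)]>1/2$. Condition (iii) is thus proved, and the LDS
is unstable.

\section{Results for two-dimensional dark vortices}

\subsection{The shape of the vortex}

In the range (\ref{range}), $\delta=S^{2}-\beta^{2}\geq0$. Equation (\ref{F}) then
forbids a maximum with $F\geq1$ (for $\delta=0$, a maximum equal to $1$ would
force $F\equiv1$). Hence $W<1$.

Next, $F$ is nondecreasing. Otherwise $F'<0$ on a bounded interval, with $F'=0$ at
both ends. The factor $F^{2}-1+\delta/r^{2}$ is nonpositive at the left end and
decreases across the interval. Then $r^{1-2\beta}F'$ strictly decreases, and it
cannot return to zero.

Introduce $\eta=-rh'/h$ and $G=r^{2}(1-W)$. They satisfy
\begin{equation}
r\eta'=G-2S\eta+\eta^{2},\qquad rW'/W=2(S+\beta-\eta). \label{eta}
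\end{equation}
By Eq.~(\ref{h}), $-r^{2S+1}h'=\int_{0}^{r}(1-W)h\,\rho^{2S+1}d\rho$. Hence $h$
decreases, and so does $(1-W)h$. Bounding the integral from below, and using
$W'\geq0$, we obtain
\begin{equation}
0<\frac{G}{2(S+1)}\leq\eta\leq S+\beta\leq2S. \label{bounds}
\end{equation}

These bounds supply a family of comparison functions, $\zeta_{c}=r^{2S}h^{c}$
with $1\leq c\leq2$. From Eq.~(\ref{eta}),
\[
r^{2}(H_{2S}-1)\zeta_{c}/\zeta_{c}=-(2-c)G+2Sc\eta-c(c-1)\eta^{2}.
\]
By Eq.~(\ref{bounds}), the last two terms add up to at least
$2Sc(2-c)\eta\geq Sc(2-c)G/(S+1)$. Since $G<r^{2}$, it follows that
\begin{equation}
H_{2S}\zeta_{c}\geq\zeta_{c}\quad\text{for }c=1+1/S;\qquad
H_{2}\zeta_{5/4}\geq\tfrac{23}{32}\zeta_{5/4}\quad\text{for }S=1. \label{super}
\end{equation}
The first inequality implies that $H_{2S}\geq1$ as a quadratic form.

\subsection{Negative energy and zero modes}

Take $a=rh'=-\eta h$ and $b=a+(2S+\alpha)h$. This vector belongs to
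$X\cap L^{2}$, as $h=O(r^{-S-\beta})$ and $S+\beta>1$. Differentiation of
Eq.~(\ref{h}) gives
\begin{align*}
H_{2S}a+Wb&=-2(S-1)(1-W)h,\\
H_{0}b+Wa&=-2(S-1)(1-W)h+2S\alpha\,a/r^{2}.
\end{align*}
Here $a<0$ and $a+b=rhW'/W\geq0$, so $b>0$. Consequently,
\begin{equation}
Q=-2(S-1)\int(1-W)h(a+b)+2S\alpha\int\frac{ab}{r^{2}}<0, \label{neg}
\end{equation}
and (i) holds. The expression vanishes only for $S=1$, $\alpha=0$, where the
vector generates a translation.

Now let $(a,b)$ be a nonzero element of $Z$. Testing its equation with
$\vartheta^{2}(a,b)$, where $\vartheta=\min(r,L)$, gives
$\int\vartheta^{2}\mathcal V\leq\int_{r<L}(|u|^{2}+|w|^{2})$. Since
$S^{2}+\beta^{2}>1$, we may take $\delta_{1}>1$ in Eq.~(\ref{V}). Then
\[
\int_{R<r<L}\left[(r^{2}-1)|u|^{2}+(\delta_{1}-1)|w|^{2}\right]
\]
is bounded independently of $L$, so $ru$ and $w$ are in $L^{2}$. Finally,
$H_{2S}a=-Wb$ with $H_{2S}\geq1$ and $W<1$ gives $\|a\|<\|b\|$. This proves (ii),
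without the need to decide whether $Z$ is trivial.

\subsection{The absence of embedded modes}

Suppose that there is a mode with real $\omega\neq0$, normalized by
Eq.~(\ref{asym}).

\emph{The case $\omega<0$.} Apply Eq.~(\ref{Wr}) with $A=L_{+}$, $v=u$, and
$\zeta=f$. By Eq.~(\ref{signs}), the integrand is positive at all $r>0$. But the
left-hand side tends to zero as $r\to0$, which is a contradiction.

\emph{The case $\omega>1$.} Let $M>0$ be the largest value taken by either $b$ or
$-a$. If $b=M$ at some point, then at that point
\[
\Delta b=(2W-1+\omega)M+Wa\geq(W+\omega-1)M>0,
\]
which is impossible at a maximum. Otherwise $-a=M>b$ at some $r>0$. There $u<0$,
so Eq.~(\ref{signs}) requires $\omega<2S^{2}/r^{2}$. Then
\[
\Delta(-a)=\left(4S^{2}/r^{2}+2W-1-\omega\right)M-Wb>(W+\omega-1)M>0,
\]
which is impossible too.

\emph{The case $0<\omega\leq1$.} Since $\kappa^{2}>\omega$, both $a$ and $b$ are
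positive at large $r$. Let $r_{a}\geq0$ be the last zero of $a$, which exists
because $a(0)=0$. If $H_{2S}\zeta_{c}\geq\omega\zeta_{c}$, then Eq.~(\ref{Wr}) with
$A=H_{2S}-\omega$ and $v=a$, taken at $r\to r_{a}$, yields
\begin{equation}
\int_{r_{a}}^{\infty}P\,B\,dr\leq0,\qquad
P\equiv\sqrt r\,W\zeta_{c},\quad B\equiv\sqrt r\,b. \label{key}
\end{equation}
We will show that this integral is positive.

Assume first that $S\geq2$, and take $c=1+1/S$, or that $S=1$ and
$\omega\leq2/3$, and take $c=5/4$. In both cases Eq.~(\ref{super}) justifies
Eq.~(\ref{key}). The weight $P$ is nondecreasing, because
\[
rP'/P=\tfrac12+2(S+\beta-\eta)+2S-c\eta\geq2S+\tfrac12-c(S+\beta)\geq0.
\]
The last inequality is exactly the upper bound on $\alpha$ in Eq.~(\ref{range}).
At $r>r_{a}$, the second equation (\ref{BdG}) gives
\begin{equation}
B''+qB=\sqrt r\,Wa>0,\qquad q\equiv1-\omega-2W+\frac1{4r^{2}}, \label{B}
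\end{equation}
and $q$ is decreasing.

We now adapt the classical comparison of adjacent half-waves, due to Sturm and
Makai \cite{Makai}, to this forced equation. Let $(r_{1},r_{0})$ be a maximal
subinterval of $(r_{a},\infty)$ on which $B<0$. It is bounded, and $B(r_{0})=0$.
Also $B'(r_{0})>0$, since by Eq.~(\ref{B}) a double zero would be a strict
minimum. For $0<s<r_{0}-r_{1}$, set $B_{\pm}(s)=\pm B(r_{0}\pm s)$. As long as
$B_{+}>0$, Eq.~(\ref{B}) implies
\[
(B_{+}'B_{-}-B_{+}B_{-}')'>\left[q(r_{0}-s)-q(r_{0}+s)\right]B_{+}B_{-}\geq0.
\]
Thus $B_{+}/B_{-}$ increases from its initial value $1$, and $B_{+}>B_{-}$
throughout the interval.

So the mirror image of each negative interval lies in the adjacent outer
positive interval, and there both $|B|$ and $P$ are at least as large as at the
original points. Different negative intervals use different positive ones.
Moreover, the outermost positive interval is unbounded. The integral in
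Eq.~(\ref{key}) is therefore positive, which is a contradiction.

There remains $S=1$ with $2/3<\omega\leq1$. Now Eq.~(\ref{key}) holds with $c=2$,
so $b$ must have a last zero $r_{0}>r_{a}$. On $(r_{0},\infty)$ we have $b>0$ and
$H_{0}b\leq-\omega b$. With all norms and integrals taken over this interval,
\[
\|b'\|^{2}\leq(1-\omega)\|b\|^{2},\qquad
\|b\|^{2}=-\int rbb'\leq\|rb\|\,\|b'\| .
\]
Hence $\|b\|^{2}\leq(1-\omega)\|rb\|^{2}$. The operator $H_{1}$ is nonnegative,
because $H_{1}f=Wf>0$. Using the Payne-P\'olya-Weinberger trial function $rb$
\cite{PPW}, we find
\[
0\leq\int rb\,H_{1}(rb)=\int r^{2}b\,H_{0}b+2\|b\|^{2}\leq(2-3\omega)\|rb\|^{2},
\]
which contradicts $\omega>2/3$. Condition (iii) holds in all cases, and the proof
of the main result is complete.

\section{Conclusion}

We have proved that the fundamental dark soliton and the vortices of all
charges are unstable in the infinite medium with the defocusing nonlinearity
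$\sim r^{\alpha}$, for every $0<\alpha\leq D$. The multiple vortices are unstable
at $\alpha=0$ as well. The growth rate in the original units is
$|k|\,\mathrm{Im}\,\omega$, where $\omega$ depends only on $D$, $S$, and $\alpha$.
In the uniform medium, the black soliton and the unit vortex are known to be
stable \cite{BGSS,GPS}. They are therefore the only stable members of these
families at $0\leq\alpha\leq D$.

It follows that the stability regions reported in Ref.~\cite{ZM} do not describe
the infinite system. They may reflect slow growth or the finite size of the
integration domain, which makes the spectrum of sound discrete. We have not
tested this explanation. The proof gives no lower bound on the growth rate, so
the states may still be long-lived in optical or atomic experiments. Dark
solitons with several notches, and values of $\alpha$ beyond the range
(\ref{range}), are not covered.

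\end{document}
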